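\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\e}{\epsilon}
\newcommand{\op}{\overline{p}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Anticommuting operators and Hurwitz's problem]
{On anticommuting operators and Hurwitz's problem on sums of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Math. Subj. Class.} 11E25, 15A66, 17B69, 68Q17.}

\begin{abstract}
We show that the product of two sums of $n$ squares is a sum of $O(n^{\sqrt2}\log^2 n)$ squares of bilinear forms, over $\CC$ and over every commutative ring in which $-1$ is a sum of squares. The previous record, due to Hrube\v s, was $O(n^{1.62})$. The formulas come from products of anticommuting operators on a graded exterior algebra. The same construction answers a question of Hrube\v s in the negative: there are $\exp(c\sqrt{\log n})$ pairwise anticommuting $n\times n$ matrices of rank at least $2n/3$. Finally, we prove that the Radon-Hurwitz bound $O(n^2/\log n)$ is not optimal over $\RR$ either.
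\end{abstract}

\maketitle

\section{Introduction}

Multiplication of real numbers, complex numbers, quaternions, and octonions turns a product of two sums of $n$ squares into a sum of $n$ squares, for $n=1,2,4$, and $8$. In 1898 Hurwitz \cite{Hu1} proved that no other $n$ will do, and asked how small $N$ can be in an identity
\begin{equation}\label{sos}
(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=f_1^2+\dots+f_N^2
\end{equation}
with bilinear forms $f_k=f_k(x,y)$. This is known as Hurwitz's problem; its history is told in \cite{Sh}. Radon \cite{Ra} and Hurwitz \cite{Hu2} solved the case $N=s$, where $r$ is at most $2\log_2 s+2$. For $r=s=n$ their formulas give $N=O(n^2/\log n)$.

Over fields, the known lower bounds for $r=s=n$ are only linear. Hrube\v s, Wigderson, and Yehudayoff \cite{HWY1} showed that a lower bound $n^{1+\e}$ over $\CC$ would force every noncommutative circuit for the permanent to have exponential size, and they proved a lower bound of order $n^{6/5}$ over $\ZZ$ \cite{HWY2}. The upper bound stood for a century, until Hrube\v s \cite{Hr2} lowered it to $O(n^{1.62})$ over $\CC$, over the Gaussian integers, and in positive characteristic. His construction does not work over $\RR$. We are not aware of any later improvement.

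Our construction bears some resemblance to the way in which Bre\v sar, \v Semrl, and \v Spenko \cite{BSS} get beyond the octonions. They work in a $\ZZ_2$-graded algebra and ask for the alternative laws from homogeneous elements only. What survives is the rule $u(vx)=-v(ux)$ for anticommuting $u,v$ of the same parity, and they control longer products by moving factors past one another with this rule. In our setting, exact anticommutation relations are imposed only on odd generators. The variables of our formulas are attached to products of these generators, and a weaker law for the products is obtained by reordering. We also use a second grading, by weight, which measures the cost of the reordering.

This is carried out in Section \ref{Sprod}. The operators used there are the vertex operators of free fermions, and their commutation rule is a special case of the Borcherds identity \cite{Bo,Kac}. We prove what we need directly. The new point is that the rule can be truncated to a matrix identity in which weights {\em add}, while the number of states of weight $a$ grows only like $e^{c\sqrt a}$.

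In Section \ref{Sshort} we deduce our main result: whenever $-1$ is a sum of squares in the ring of coefficients, one can take $N=O(n^{\sqrt2}\log^2n)$ for $r=s=n$. There are two further consequences. Over $\CC$, relaxing $N=s$ to $N=8s$ allows $r$ to grow from $2\log_2s+2$ to $e^{\sqrt{\log s}}$. And $O(\log n)$ is far from being a bound for the number of pairwise anticommuting $n\times n$ matrices of rank at least $2n/3$; this settles \cite[Question 1]{Hr1}. In Section \ref{Sreal} we turn to real coefficients and obtain, by a different use of anticommuting operators, $N=O(n^2/(\log n)^{1.23})$. We do not determine the true order of growth of $N$ over any ring, and in particular we prove no new lower bound.

The work closest to ours is \cite{Hr2}, which also attaches variables to products of anticommuting matrices. There the unwanted terms are removed with the help of orthogonal representations of a graph. Section \ref{Sreal} follows that scheme, whereas Sections \ref{Sprod} and \ref{Sshort} do not.

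\section{Preliminaries}\label{Sprel}

Here we fix the notation and reduce Hurwitz's problem to a question about integer matrices. Logarithms are natural unless a base is shown.

Let $R$ be a commutative ring with unity. We write $\sigma_R(r,s)$ for the least $N$ such that \eqref{sos} holds with bilinear forms over $R$, and $\sigma_R(n)$ for $\sigma_R(n,n)$. Setting variables equal to zero shows that $\sigma_R$ is nondecreasing in both arguments. Splitting the variables into blocks gives
\begin{equation}\label{tile}
\sigma_R(n)\le \lceil n/r\rceil\,\lceil n/s\rceil\,\sigma_R(r,s).
\end{equation}

\begin{definition}
A {\em commutator system of size $[r,s,M]$} consists of integer $M\times s$ matrices $A_i,C_i$ and integer $s\times M$ matrices $B_i,D_i$, $1\le i\le r$, such that
\begin{equation}\label{system}
B_jA_i-D_iC_j=\delta_{ij}I_s\quad\mbox{for all $i,j$.}
\end{equation}
\end{definition}

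Given such a system, we may decrease $r$ and $s$ by deleting matrices, rows, and columns, and we may increase $M$ by adding zeros. The passage from products to squares in the next lemma is standard, cf.\ \cite{HWY1,Hr2}.

\begin{lemma}\label{Lsq}
Suppose there is a commutator system of size $[r,s,M]$.
\begin{enumerate}
\item[(i)] If $q(x)$ and $q'(y)$ are integer quadratic forms in $r$ and $s$ variables, then $q(x)q'(y)$ is a sum of $2M$ products of two integer bilinear forms.
\item[(ii)] $\sigma_\CC(r,s)\le 4M$.
\item[(iii)] If $-1$ is a sum of $\ell$ squares in $R$, then $\sigma_R(r,s)\le 4(2\ell+1)M+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A(x)=\sum x_iA_i$, and similarly for $B,C,D$. By \eqref{system},
$$
(x^Tx')(y^Ty')=\bigl(B(x')^Ty'\bigr)^T\bigl(A(x)y\bigr)-\bigl(D(x)^Ty'\bigr)^T\bigl(C(x')y\bigr).
$$
Choose integer matrices $G,G'$ with $q(x)=x^TGx$ and $q'(y)=y^TG'y$. Substituting $x'=Gx$ and $y'=G'y$ proves (i). Over $\CC$ the product $fg$ is the sum of the squares of $(f+g)/2$ and $\sqrt{-1}(f-g)/2$, which gives (ii).

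For (iii), put $\lambda(x)=\sum x_i$, $e(x)=\sum_{i<j}x_ix_j$, and $q(x)=\sum x_i^2=\lambda(x)^2-2e(x)$, and use the same notation for $y$. Then
$$
q(x)q(y)=\bigl(\lambda(x)\lambda(y)\bigr)^2-2\bigl(e(x)\lambda(y)^2+q(x)e(y)\bigr).
$$
By (i), the right-hand side is a square plus $4M$ terms of the form $2fg$. Each such term equals $(f+g)^2-f^2-g^2$, and so is a sum of $2\ell+1$ squares over $R$.
\end{proof}

Let $p(n)$ be the number of partitions of $n$, and put $\op(n)=p(0)+\dots+p(n)$. Cutting a Young diagram along its diagonal shows that $p(n)$ is also the number of pairs $(S,T)$ of finite sets of nonnegative integers with
\begin{equation}\label{frob}
|S|=|T|\quad\mbox{and}\quad \sum_{j\in S}\bigl(j+\tfrac12\bigr)+\sum_{j\in T}\bigl(j+\tfrac12\bigr)=n.
\end{equation}
With $c=\pi\sqrt{2/3}$ we have
\begin{equation}\label{HR}
p(n)\sim\frac{e^{c\sqrt n}}{4\sqrt3\,n},\qquad \op(n)\sim\frac{e^{c\sqrt n}}{2\sqrt3\,c\sqrt n}.
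\end{equation}
The first formula is the theorem of Hardy and Ramanujan \cite{HR}, and the second follows from it by summation.

\section{Products of anticommuting operators}\label{Sprod}

Let $\Lambda$ be the exterior algebra over $\ZZ$ on generators $\xi_j^+$ and $\xi_j^-$, $j\ge0$, which we call {\em letters}. Fix an order of the letters. The increasing products of letters will be called {\em monomials}; they form a basis of $\Lambda$. We write $\langle y',v\rangle$ for the coefficient of the monomial $y'$ in $v\in\Lambda$.

The {\em weight} of a letter is $|\xi_j^\pm|=j+\frac12$, and the weight $|x|$ of a monomial $x$ is the sum of the weights of its letters. A monomial is {\em balanced} if it has as many letters with sign $+$ as with sign $-$. It then has even length and integer weight. Let $V_n$ be the span of the balanced monomials of weight $n$, with $V_n=0$ for $n<0$, and let $V=\bigoplus_n V_n$. By \eqref{frob}, $V_n$ has rank $p(n)$.

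We denote left multiplication by $\xi_l^\e$ again by $\xi_l^\e$. Let $\partial_l^\e$ be the odd derivation that maps $\xi_l^\e$ to $1$ and all other letters to $0$. Any two of these operators anticommute, except that $\partial_l^\e\xi_l^\e+\xi_l^\e\partial_l^\e=1$. To the letter $u=\xi_j^\e$ we attach two formal series with operator coefficients,
\begin{equation}\label{cd}
c_u(z)=\sum_{l\ge j}\binom lj z^{l-j}\xi_l^\e,\qquad
d_u(z)=\sum_{l\ge0}\binom{-l-1}{j}z^{-l-1-j}\partial_l^{-\e}.
\end{equation}
They result from applying $\frac1{j!}\frac{d^j}{dz^j}$ to the series for $\xi_0^\e$. Define a bilinear form $\kappa$ on the span of the letters by
$$
\kappa(\xi_i^\e,\xi_j^{-\e})=(-1)^i\binom{i+j}{i},\qquad \kappa(\xi_i^\e,\xi_j^{\e})=0.
$$
Applying $\frac1{i!\,j!}\frac{\partial^i}{\partial w^i}\frac{\partial^j}{\partial z^j}$ to $\sum_{l\ge0}z^lw^{-l-1}=(w-z)^{-1}$, we get the rule on which everything else rests.

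\smallskip
(a) Any two $c$-series anticommute, and so do any two $d$-series. For letters $u,v$,
$$
d_u(w)c_v(z)+c_v(z)d_u(w)=\kappa(u,v)(w-z)^{-|u|-|v|},
$$
where the right-hand side is expanded in nonnegative powers of $z$.
\smallskip

Since $\kappa(\xi_j^{-\e},\xi_i^{\e})=(-1)^{i+j}\kappa(\xi_i^\e,\xi_j^{-\e})$, we also have the following.

\smallskip
(b) As rational functions, $\kappa(v,u)(z-w)^{-|u|-|v|}=-\kappa(u,v)(w-z)^{-|u|-|v|}$.
\smallskip

Put $u(z)=c_u(z)+d_u(z)$. The {\em normal product} $N\bigl(u_1(z_1),\dots,u_k(z_k)\bigr)$ is defined by multiplying out $u_1(z_1)\cdots u_k(z_k)$ and then, in each of the $2^k$ terms, moving the $d$-factors to the right of the $c$-factors as if they anticommuted with them. The empty normal product is the identity. Only finitely many $\partial_l^\e$ act nontrivially on a given monomial, and only finitely many $\xi_l^\e$ divide a given monomial. Together with (a), this shows:

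\smallskip
(c) The normal product is alternating in its arguments. For monomials $y$ and $y'$, the entry $\langle y',N(\ldots)y\rangle$ is a Laurent polynomial in the $z_i$ with integer coefficients.
\smallskip

In particular, the variables $z_i$ may coincide. For a balanced monomial $x=v_1\cdots v_l$ we put $x(z)=N\bigl(v_1(z),\dots,v_l(z)\bigr)$. A term of $c_u(z)$ or $d_u(z)$ that changes the weight by $t$ carries the power $z^{t-|u|}$. If $u$ has sign $\e$, then this term changes the difference between the numbers of letters with signs $+$ and $-$ by $\e1$. Hence:

\smallskip
(d) On $V$ we have $x(z)=\sum_{j\in\ZZ}x_jz^{j-|x|}$, where the $x_j$ are $\ZZ$-linear operators with $x_jV_n\subseteq V_{n+j}$.
\smallskip

Finally, let $\beta$ be the bilinear form on $\Lambda$ for which products of different lengths are orthogonal and
\begin{equation}\label{beta}
\beta(u_1\cdots u_k,v_1\cdots v_k)=(-1)^{k(k-1)/2}\det\bigl(\kappa(u_i,v_j)\bigr).
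\end{equation}
By multilinearity, \eqref{beta} also holds when the $u_i$ are linear combinations of letters.

The first two lemmas belong to the folklore of vertex algebras, see \cite{Kac}. We include the proofs, since we need the exact coefficients over $\ZZ$.

\begin{lemma}\label{Lwick}
Let $x,x',y,y'$ be balanced monomials, and let $m=|x|+|x'|$. Then
$$
(w-z)^m\langle y',x'(w)x(z)y\rangle\quad\mbox{and}\quad (w-z)^m\langle y',x(z)x'(w)y\rangle
$$
are one and the same Laurent polynomial $F(z,w)$, and $F(1,1)=\beta(x',x)\langle y',y\rangle$.
\end{lemma}

\begin{proof}
Let $x'=u_1\cdots u_k$ and $x=v_1\cdots v_l$. To bring a term of $x'(w)x(z)$ into normal order, we must move its $d$-factors that come from $x'$ past its $c$-factors that come from $x$. By (a), each such move produces two terms. In one of them the two factors are interchanged and the sign is reversed. In the other they are replaced by a scalar series. Collecting the terms, we obtain Wick's formula
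\begin{equation}\label{wick}
x'(w)x(z)=\sum_{\mathcal M}{\rm sgn}(\mathcal M)\prod_{(i,j)\in\mathcal M}\frac{\kappa(u_i,v_j)}{(w-z)^{|u_i|+|v_j|}}\;N_{\mathcal M}.
\end{equation}
Here $\mathcal M$ runs over the partial matchings between $\{1,\dots,k\}$ and $\{1,\dots,l\}$, and $N_{\mathcal M}$ is the normal product of the unmatched $u_i(w)$ and $v_j(z)$ in their original order. The sign is that of the permutation which rearranges $u_1,\dots,u_k,v_1,\dots,v_l$ so that the matched pairs $u_i,v_j$ come first, followed by the unmatched letters in their original order. The fractions are expanded in nonnegative powers of $z$.

Compare \eqref{wick} with the corresponding formula for $x(z)x'(w)$. Interchanging the two blocks of letters is an even permutation, as $k$ and $l$ are even. Interchanging the letters in a matched pair gives a sign, which is cancelled by the sign in (b). The change in the order of the unmatched letters is absorbed by $N_{\mathcal M}$, which is alternating. Thus $x(z)x'(w)$ is also given by the right-hand side of \eqref{wick}, with the fractions now expanded in nonnegative powers of $w$.

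The exponent of $w-z$ in the denominator of a term is the total weight of the matched letters. It is at most $m$, with equality only if every letter is matched. Multiplication by $(w-z)^m$ therefore clears all denominators and makes the two expansions equal, and by (c) their entries are Laurent polynomials. At $z=w=1$ only the complete matchings contribute. For them $N_{\mathcal M}$ is the identity, and the sum of their coefficients is \eqref{beta}.
\end{proof}

\begin{lemma}\label{Lcomm}
Let $x,x'$ be balanced monomials with $m=|x|+|x'|\ge1$. For all $\mu,\nu\in\ZZ$ the following identity holds on $V$:
\begin{equation}\label{comm}
\sum_{k=0}^{m-1}(-1)^k\binom{m-1}{k}\bigl(x'_{\mu+k}x_{\nu-k}-x_{\nu-k}x'_{\mu+k}\bigr)=\delta_{\mu+\nu,0}\,\beta(x',x)\,{\rm id}.
\end{equation}
\end{lemma}

\begin{proof}
Both sides raise the weight by $\tau=\mu+\nu$. It is thus enough to compare their entries for balanced monomials $y,y'$ with $|y'|-|y|=\tau$. Put
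$$
f_j=\langle y',x'_{\tau-j}x_jy\rangle,\qquad g_j=\langle y',x_jx'_{\tau-j}y\rangle.
$$
By (d), $f_j=0$ for $j<-|y|$ and $g_j=0$ for $j>|y'|$. The two series in Lemma \ref{Lwick} are homogeneous in $z,w$, so we may set $w=1$ in them. This gives a Laurent polynomial $\Phi(z)=\sum\Phi_jz^j$ such that
$$
\Phi(z)=(1-z)^m\sum_jf_jz^j=(1-z)^m\sum_jg_jz^j,\qquad \Phi(1)=\beta(x',x)\langle y',y\rangle.
$$
Let $h_j$ and $h'_j$ be the coefficients of $z^j$ in $(1-z)^{m-1}\sum f_iz^i$ and in $(1-z)^{m-1}\sum g_iz^i$, respectively. Then
$$
\Phi_j=h_j-h_{j-1}=h_j'-h'_{j-1}.
$$
Now $h_j=0$ for all sufficiently negative $j$, and $h_j'=0$ for all sufficiently large $j$. Consequently $\sum_{j\le\nu}\Phi_j=h_\nu$ and $\sum_{j>\nu}\Phi_j=-h'_\nu$. So $\Phi(1)=h_\nu-h_\nu'$, and this difference is precisely the entry of the left-hand side of \eqref{comm}.
\end{proof}

The right-hand side of \eqref{comm} is useful only if $\beta$ is nondegenerate, and we want this over $\ZZ$.

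\begin{lemma}\label{Ldual}
Let $x^1,\dots,x^r$, $r=p(a)$, be the balanced monomials of weight $a\ge1$. Then there exist $\check x^1,\dots,\check x^r\in V_0\oplus\dots\oplus V_a$ such that $\beta(\check x^j,x^i)=\delta_{ij}$.
\end{lemma}

\begin{proof}
For a letter $u=\xi_j^\e$ put $\check u=\sum_{i=0}^j\binom ji\xi_i^{-\e}$. Then $\kappa(\check u,\xi_l^{-\e})=0$. The $j$-th finite difference of the polynomial $i\mapsto\binom{i+l}{l}$ at $i=0$ equals $\binom lj$, and so
$$
\kappa(\check u,\xi_l^{\e})=\sum_{i=0}^j(-1)^i\binom ji\binom{i+l}{l}=(-1)^j\binom lj.
$$
Thus, for letters $u$ and $v$, we have $\kappa(\check u,v)=0$ unless $v=u$ or $|v|>|u|$, while $\kappa(\check u,u)=\pm1$.

Let $x=u_1\cdots u_k$ be a balanced monomial of weight $a$. The element $\check u_1\cdots\check u_k$ is an integer combination of balanced monomials of weight at most $a$. Pair it with a balanced monomial $v_1\cdots v_k$ of weight $a$. A nonzero term of the determinant $\det(\kappa(\check u_i,v_j))$ matches every $u_i$ either with the same letter or with a heavier one. The total weights being equal, the second possibility never occurs. The pairing is therefore $\pm1$ if $v_1\cdots v_k=x$, and $0$ otherwise. It remains to adjust the signs.
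\end{proof}

We can now prove the result for which this section was written.

\begin{theorem}\label{Tsys}
For all integers $a\ge1$ and $b\ge0$ there is a commutator system of size $[\,p(a),\ \op(b),\ \op(a+b)\,]$.
\end{theorem}

\begin{proof}
Let $\pi_n$ be the projection of $V$ onto $V_0\oplus\dots\oplus V_n$ that annihilates the other summands, and put $Y=\pi_bV$, $Z=\pi_{a+b}V$. For balanced monomials $x$ and $x'$ with $|x|=a$ and $|x'|\le a$, define
$$
P(x)=\sum_{|j|\le a+b}x_j,\qquad Q(x')=\sum_{k=0}^{m-1}(-1)^k\binom{m-1}{k}x'_{k-a},\quad\mbox{where $m=a+|x'|$.}
$$
The indices $k-a$ in the second sum lie between $-a$ and $a$. So $Q(x')$ changes weights by at most $a$, that is,
\begin{equation}\label{band}
Q(x')\pi_b=\pi_{a+b}Q(x')\pi_b,\qquad \pi_bQ(x')=\pi_bQ(x')\pi_{a+b}.
\end{equation}

Let $|\tau|\le b$, and consider the component of $Q(x')P(x)-P(x)Q(x')$ that raises the weight by $\tau$. In this component $x'_{k-a}$ is paired with $x_{\tau+a-k}$. Since $|\tau+a-k|\le a+b$, each of these operators does occur in $P(x)$. The component is therefore the left-hand side of \eqref{comm} with $\mu=-a$ and $\nu=\tau+a$, and it equals $\delta_{\tau,0}\beta(x',x)\,{\rm id}$. The components with $|\tau|>b$ disappear when multiplied by $\pi_b$ from both sides. Hence
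$$
\pi_b\bigl(Q(x')P(x)-P(x)Q(x')\bigr)\pi_b=\beta(x',x)\pi_b.
$$

Extend $Q$ linearly to $\pi_aV$. This identity and \eqref{band} remain true. With the elements from Lemma \ref{Ldual}, put $P_i=P(x^i)$ and $Q_j=Q(\check x^j)$. By \eqref{band} we may insert $\pi_{a+b}$ between the factors of both products, and we arrive at
$$
(\pi_bQ_j|_Z)(\pi_{a+b}P_i|_Y)-(\pi_bP_i|_Z)(Q_j|_Y)=\delta_{ij}\,{\rm id}_Y.
$$
Since $Y$ and $Z$ are free of ranks $\op(b)$ and $\op(a+b)$, this is \eqref{system}.
\end{proof}

\section{Short composition formulas}\label{Sshort}

All that is left is to choose $a$ and $b$. Our main result reads as follows.

\begin{theorem}\label{MT}
Let $R$ be a commutative ring in which $-1$ is a sum of squares. Then
$$
\sigma_R(n)=O\bigl(n^{\sqrt2}\log^2n\bigr).
$$
More generally, for $r,s\ge2$,
$$
\log\sigma_R(r,s)\le\sqrt{\log^2r+\log^2s}+O(\log\log(rs)).
$$
The implied constants depend only on the number of squares needed for $-1$.
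\end{theorem}

\begin{proof}
Let $a$ and $b$ be the least positive integers with $p(a)\ge r$ and $p(b)\ge s$. By \eqref{HR}, the quotients $p(a)/p(a-1)$ are bounded, so $p(a)=O(r)$. Using \eqref{HR} again we get
$$
a=O(\log^2r),\qquad e^{c\sqrt a}=O(ra),
$$
and the same holds for $b$ and $s$. By Theorem \ref{Tsys}, Lemma \ref{Lsq}\,(iii), and \eqref{HR},
$$
\sigma_R(r,s)=O\bigl(\op(a+b)\bigr)=O\bigl(e^{c\sqrt{a+b}}/\sqrt{a+b}\,\bigr).
$$
Since $c\sqrt{a+b}$ is the Euclidean length of the vector $(c\sqrt a,c\sqrt b)$, the second assertion follows from the triangle inequality. If $r=s=n$, then $a=b$, and the bound becomes
$$
O\bigl((na)^{\sqrt2}a^{-1/2}\bigr)=O\bigl(n^{\sqrt2}a\bigr)=O\bigl(n^{\sqrt2}\log^2n\bigr).\qedhere
$$
\end{proof}

\begin{remark}
The theorem applies to $\CC$, to $\ZZ[\sqrt{-1}]$, to the $p$-adic fields, and to all fields of positive characteristic. By Lemma \ref{Lsq}\,(i), the same bounds hold over every commutative ring for the number of products of two bilinear forms needed to express the left-hand side of \eqref{sos}. This is the bilinear complexity studied in \cite{HWY1}. In particular, a lower bound $n^{1+\e}$ of the kind sought there can hold only with $\e\le\sqrt2-1$.
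\end{remark}

Next we take $a$ much smaller than $b$.

\begin{lemma}\label{Lnear}
For every sufficiently large $s$ there is a commutator system of size $[r,s,2s]$ with $r\ge e^{\sqrt{\log s}}$.
\end{lemma}

\begin{proof}
Let $b$ be the least integer with $\op(b)\ge s$, and put $a=\lfloor 6\sqrt b/(5c)\rfloor$. As $s\to\infty$, \eqref{HR} gives $\op(b)\sim s$ and $c\sqrt b\sim\log s$. Moreover, $c\sqrt{a+b}-c\sqrt b\to3/5$. Therefore
$$
\op(a+b)\sim e^{3/5}s,\qquad \log p(a)\sim c\sqrt a\sim\sqrt{\tfrac65\log s}.
$$
Since $e^{3/5}<2$, the claim follows from Theorem \ref{Tsys}.
\end{proof}

By Lemma \ref{Lsq}\,(ii), we obtain the following counterpart of the Radon-Hurwitz theorem.

\begin{corollary}\label{Cnear}
If $s$ is sufficiently large and $r\le e^{\sqrt{\log s}}$, then $\sigma_\CC(r,s)\le8s$.
\end{corollary}

A family of pairwise anticommuting invertible complex $n\times n$ matrices has $O(\log n)$ members. Hrube\v s \cite{Hr1} proved that this remains true when the ranks are at least $n-O(n/\log n)$, and asked whether ranks at least $2n/3$ suffice. They do not, and neither does any other fixed proportion less than $1$.

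\begin{corollary}\label{Canti}
Let $0<\e<1$. For infinitely many $n$ there are at least $\exp\bigl(\frac\e2\sqrt{\log n}\bigr)$ pairwise anticommuting integer $n\times n$ matrices whose squares have rank at least $(1-\e)n$.
\end{corollary}

\begin{proof}
Take a system from Lemma \ref{Lnear}. On $W=\QQ^s\oplus\QQ^{2s}\oplus\QQ^{2s}\oplus\QQ^s$ define
\begin{align*}
e_i(y,z,z',y')&=(0,\ A_iy,\ C_iy,\ B_iz-D_iz'),\\
t(y,z,z',y')&=(0,0,0,y),\\
g(y,z,z',y')&=(y,-z,-z',y').
\end{align*}
Adding \eqref{system} for $(i,j)$ and for $(j,i)$, we see that $e_ie_j+e_je_i=2\delta_{ij}t$. Also, $g^2=1$ and $ge_i=-e_ig$. Let $M=\lceil3/\e^2\rceil$, and on $W^{\otimes M}$ put
$$
E_i=\sum_{k=1}^Mg^{\otimes(k-1)}\otimes e_i\otimes1^{\otimes(M-k)},\qquad
T=\sum_{k=1}^M1^{\otimes(k-1)}\otimes t\otimes1^{\otimes(M-k)}.
$$
Summands of $E_i$ and $E_j$ with different $k$ anticommute, so $E_iE_j+E_jE_i=2\delta_{ij}T$. The size of these matrices is $n=(6s)^M$.

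Let us estimate the kernel of $T$. The operator $t$ has $s$ nilpotent Jordan blocks of size $2$, which fill one third of $W$, and $4s$ blocks of size $1$. Accordingly, $W^{\otimes M}$ is a direct sum of $T$-invariant subspaces $(\QQ^2)^{\otimes l}$, and those with a given $l$ fill the proportion $\binom Ml(\frac13)^l(\frac23)^{M-l}$ of the space. On $(\QQ^2)^{\otimes l}$, $T$ is the lowering operator of $\mathfrak{sl}_2$, so its kernel has dimension $\binom l{\lfloor l/2\rfloor}\le2^l/\sqrt{l+1}$. By the Cauchy-Schwarz inequality,
$$
\Bigl(\frac{\dim\ker T}{n}\Bigr)^2\le\sum_{l=0}^M\binom Ml\Bigl(\frac13\Bigr)^l\Bigl(\frac23\Bigr)^{M-l}\frac1{l+1}\le\frac3{M+1}\le\e^2.
$$
Thus $E_i^2=T$ has rank at least $(1-\e)n$. Finally, $\log s\sim(\log n)/M$ and $M<4/\e^2$. Hence $\log r\ge\sqrt{\log s}\ge\frac\e2\sqrt{\log n}$ for all large $s$.
\end{proof}

\begin{remark}
One could also feed the formulas of \cite{Hr2} into the above tensor power argument. That would already exceed $O(\log n)$, but it would give only a fixed power of $\log n$.
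\end{remark}

\section{Real composition formulas}\label{Sreal}

The squares in Lemma \ref{Lsq} come with both signs, so the preceding section says nothing about $\sigma_\RR$. Here we show that the Radon-Hurwitz bound can nevertheless be improved over $\RR$. The first lemma is a version of the scheme from \cite{Hr2}: for each pair of variables, either two operators anticommute or two vectors are orthogonal.

\begin{lemma}\label{Lreal}
Let $\zeta_1,\dots,\zeta_{2r}$ be unit vectors in $\RR^t$, let $b$ be a symmetric bilinear form on $\FF_2^d$, and let $u_1,\dots,u_{2r}\in\FF_2^d$. Suppose that $b(u_i,u_i)=1$ for all $i$, and that $b(u_i,u_j)=0$ whenever $i\ne j$ and $\zeta_i^T\zeta_j\ne0$. Then $\sigma_\RR(r,2^d)\le t2^d$.
\end{lemma}

\begin{proof}
The map $u\mapsto b(u,u)$ is linear, so $\omega(u,v)=b(u,v)+b(u,u)b(v,v)$ is an alternating bilinear form. Write $\omega(u,v)=\phi(u,v)+\phi(v,u)$ with $\phi$ bilinear. On the Euclidean space with orthonormal basis $\{e_v\,|\,v\in\FF_2^d\}$, define orthogonal operators $\Gamma_u$ by $\Gamma_ue_v=(-1)^{\phi(u,v)}e_{u+v}$. Then $\Gamma_u\Gamma_v=(-1)^{\phi(u,v)}\Gamma_{u+v}$, whence
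$$
\Gamma_u\Gamma_v=(-1)^{\omega(u,v)}\Gamma_v\Gamma_u,\qquad \Gamma_u^T=(-1)^{\phi(u,u)}\Gamma_u.
$$
After renumbering, we may assume that $\phi(u_i,u_i)$ has the same value for $i=1,\dots,r$. For these $i$ put $L_i=\zeta_i\otimes\Gamma_{u_i}$, a $t2^d\times2^d$ matrix with $L_i^TL_i=I$. If $i\ne j$, then
$$
L_i^TL_j+L_j^TL_i=\pm(\zeta_i^T\zeta_j)\bigl(\Gamma_{u_i}\Gamma_{u_j}+\Gamma_{u_j}\Gamma_{u_i}\bigr)=0,
$$
because either $\zeta_i^T\zeta_j=0$ or $\omega(u_i,u_j)=1$. So the coordinates of $\sum x_iL_iy$ satisfy \eqref{sos}.
\end{proof}

We apply the lemma to tensor powers of the root system $E_8$. The gap between its orthogonality relations over $\RR$ and over $\FF_2$ was exploited earlier, for a problem on zero-error communication, by Leung, Man\v cinska, Matthews, Ozols, and Roy \cite{LMMOR}.

\begin{theorem}\label{Treal}
Let $\gamma=\log15/\log9>1.23$. For all $n\ge512$,
$$
\sigma_\RR(n)\le\frac{120\,n^2}{(\log_2n)^\gamma}.
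$$
\end{theorem}

\begin{proof}
Let $L\subset\RR^8$ be the $E_8$ lattice and $\Delta$ the set of its $120$ positive roots. We have $\alpha^T\alpha=2$ for $\alpha\in\Delta$, and $\alpha^T\alpha'\in\{0,\pm1\}$ for distinct $\alpha,\alpha'\in\Delta$. Equip the $9$-dimensional space $\FF_2\oplus L/2L$ with the form
$$
b_0\bigl((\lambda,v),(\lambda',v')\bigr)=\lambda\lambda'+v^Tv'\pmod2,
$$
and put $u_\alpha=(1,\alpha+2L)$. Then $b_0(u_\alpha,u_\alpha)=1$, while $b_0(u_\alpha,u_{\alpha'})=0$ if $\alpha$ and $\alpha'$ are distinct and not orthogonal.

Let $k\ge1$. To each $(\alpha_1,\dots,\alpha_k)\in\Delta^k$ assign the vectors
$$
\zeta=2^{-k/2}\alpha_1\otimes\dots\otimes\alpha_k\in\RR^{8^k},\qquad u=u_{\alpha_1}\otimes\dots\otimes u_{\alpha_k}\in\FF_2^{9^k},
$$
and let $b=b_0^{\otimes k}$. Clearly $\zeta$ is a unit vector and $b(u,u)=1$. Take two distinct $k$-tuples whose vectors $\zeta,\zeta'$ are not orthogonal. In a position where the tuples differ, the two roots are distinct and not orthogonal, and so $b(u,u')=0$. Lemma \ref{Lreal} now yields
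$$
\sigma_\RR(r,s)\le8^ks,\quad\mbox{where $r=120^k/2$ and $s=2^{9^k}$.}
$$

Choose the largest $k$ with $s\le n$. Then $r\le s\le n$, and \eqref{tile} gives
$$
\sigma_\RR(n)\le\frac{2n}r\cdot\frac{2n}s\cdot8^ks=\frac{8n^2}{15^k}.
$$
By the choice of $k$ we have $15^{k+1}=(9^{k+1})^\gamma>(\log_2n)^\gamma$, which completes the proof.
\end{proof}

It remains open whether $\sigma_\RR(n)=O(n^{2-\e})$ for some $\e>0$, and whether $\sqrt2$ is the true exponent over $\CC$.

\begin{thebibliography}{99}

\bibitem{Bo} R.\,E. Borcherds, Vertex algebras, Kac-Moody algebras, and the Monster, {\em Proc. Nat. Acad. Sci. U.S.A.} {\bf 83} (1986), 3068--3071.

\bibitem{BSS} M. Bre\v sar, P. \v Semrl, \v S. \v Spenko, On locally complex algebras and low-dimensional Cayley-Dickson algebras, {\em J. Algebra} {\bf 327} (2011), 107--125.

\bibitem{HR} G.\,H. Hardy, S. Ramanujan, Asymptotic formulae in combinatory analysis, {\em Proc. London Math. Soc.} (2) {\bf 17} (1918), 75--115.

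\bibitem{Hr1} P. Hrube\v s, On families of anticommuting matrices, {\em Linear Algebra Appl.} {\bf 493} (2016), 494--507; arXiv:1412.5893.

\bibitem{Hr2} P. Hrube\v s, A subquadratic upper bound on sum-of-squares composition formulas, in: {\em 39th Computational Complexity Conference (CCC 2024)}, LIPIcs {\bf 300}, 2024.

\bibitem{HWY1} P. Hrube\v s, A. Wigderson, A. Yehudayoff, Non-commutative circuits and the sum-of-squares problem, {\em J. Amer. Math. Soc.} {\bf 24} (2011), 871--898.

\bibitem{HWY2} P. Hrube\v s, A. Wigderson, A. Yehudayoff, An asymptotic bound on the composition number of integer sums of squares formulas, {\em Canad. Math. Bull.} {\bf 56} (2013), 70--79.

\bibitem{Hu1} A. Hurwitz, \"Uber die Composition der quadratischen Formen von beliebig vielen Variabeln, {\em Nachr. Ges. Wiss. G\"ottingen} (1898), 309--316.

\bibitem{Hu2} A. Hurwitz, \"Uber die Komposition der quadratischen Formen, {\em Math. Ann.} {\bf 88} (1923), 1--25.

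\bibitem{Kac} V. Kac, {\em Vertex algebras for beginners}, 2nd ed., Amer. Math. Soc., 1998.

\bibitem{LMMOR} D. Leung, L. Man\v cinska, W. Matthews, M. Ozols, A. Roy, Entanglement can increase asymptotic rates of zero-error classical communication over classical channels, {\em Comm. Math. Phys.} {\bf 311} (2012), 97--111.

\bibitem{Ra} J. Radon, Lineare Scharen orthogonaler Matrizen, {\em Abh. Math. Sem. Univ. Hamburg} {\bf 1} (1922), 1--14.

\bibitem{Sh} D.\,B. Shapiro, {\em Compositions of quadratic forms}, Walter de Gruyter, 2000.

\end{thebibliography}

\end{document}
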